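\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\varepsilon}
\renewcommand{\div}{{\rm div}\,}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cN{{\mathcal N}}
\def\MM{{\mathbb M}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\title{A Lagrangian method for the mean-field limit of particles with Coulomb-type interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study first order particle systems whose odd interaction kernel is as singular as the Coulomb force. In the plane we prove that Dobrushin's estimate survives the singularity: a solution with bounded density is stable, in the quadratic Wasserstein distance, among all non-negative measure solutions. The mean-field limit then holds as soon as the initial empirical measures converge in that distance, with no condition on the energy, on the distances between particles, or on the sign of the interaction. In higher dimension we treat repulsive Coulomb-type potentials whose Fourier transform may change sign. We also treat point vortices of both signs when the two parts of the vorticity have disjoint supports. The proofs rest on a Lagrangian change of coordinates in which the velocity is truncated at a variable scale.
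\end{abstract}

\section{Introduction}

\subsection{Presentation of the system}

Let $d\geq2$. We consider $N$ particles of $\R^d$, with weights $a_i>0$ of sum $1$, which obey
$$
\dot x_i=\sum_{j\neq i}a_jK(x_i-x_j),\qquad 1\leq i\leq N. \leqno{(P)}
$$
The mean-field problem is to show that the empirical measure $\mu_t=\sum_ia_i\delta_{x_i(t)}$ stays close to a solution of
$$
\partial_t\rho+\div(\rho u)=0,\qquad u=K*\rho. \leqno{(MF)}
$$
The kernel $K:\R^d\setminus\{0\}\to\R^d$ will always be \emph{odd}, of class $C^3$, and at most as singular as the Coulomb force:
$$
|\nabla^kK(x)|\leq\Lambda|x|^{-k}\big(1+|x|^{1-d}\big),\qquad 0\leq k\leq3. \leqno{(H_1)}
$$
Our first result also uses the following condition, which is contained in $(H_1)$ when $d=2$:
$$
|K(x)|\leq\Lambda|x|^{-1}\quad\mbox{for }|x|\leq1. \leqno{(H_2)}
$$
In the plane, the main examples are point vortices ($K=x^\perp/(2\pi|x|^2)$, for which $(MF)$ is the Euler equation), Newtonian repulsion or attraction ($K=\pm x/|x|^2$), and edge dislocations. For the latter $K=-\MM\nabla g$, where
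$$
g(x)=-\log|x|+\frac{x_1^2}{|x|^2},
$$
and $\MM$ is the identity or the projection on the glide direction $e_1$. The Fourier transform of this potential is a multiple of $\xi_2^2/|\xi|^4$, so it vanishes on a line.

We denote by $W_2$ the quadratic Wasserstein distance. A \emph{curve} is a narrowly continuous family of probability measures on $\R^d$, indexed by $[0,T]$, with bounded second moments. A \emph{test function} is a $C^1$ function $\psi(t,x)$ such that $\nabla^2\psi$ is continuous and bounded and $|\partial_t\psi|\leq C(1+|x|^2)$.

\begin{defi}\label{defsol}
A \emph{bounded solution} is a curve of densities $\rho_t\leq M$, where $M\geq1$, which solves $(MF)$ in the sense of distributions. Under $(H_2)$, a \emph{measure solution} is a curve $\mu_t$ such that for all $t_0<t_1$ and every test function $\psi$ on $[t_0,t_1]\times\R^d$,
\begin{multline}\label{weak}
\Big|\Big[\int\psi\,d\mu_t\Big]_{t_0}^{t_1}-\int_{t_0}^{t_1}\Big(\int\partial_t\psi\,d\mu_t+\frac12\iint_{x\neq y}\big(\nabla\psi(x)-\nabla\psi(y)\big)\cdot K(x-y)\,d\mu_td\mu_t\Big)dt\Big|\\
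\leq\Lambda\int_{t_0}^{t_1}\|\nabla^2\psi\|_{L^\infty}\,(\mu_t\otimes\mu_t)(\{x=y\})\,dt.
\end{multline}
\end{defi}

This is the symmetrized formulation of Delort and Schochet \cite{De,Sc}, with room for a defect on the diagonal as in Poupaud \cite{Po}. For any odd kernel, the left-hand side of \eqref{weak} vanishes along a solution of $(P)$ without collision.

\begin{rem}\label{sticky}
Under $(H_1)$ and $(H_2)$, a solution of $(P)$ can be continued as a measure solution by merging the particles that collide. Indeed, let $t^*$ be a finite maximal time. Testing with $|x|^2$ shows that the particles stay bounded, and $\int\psi\,d\mu_t$ is Lipschitz in $t$ for $\psi\in C_c^2$. So $\mu_t$ has a limit at $t^*$, with at most $N$ atoms. The limit points of $x_i(t)$ form a connected set of atoms, hence $x_i$ converges. Two of the limits coincide; we merge them and start again, at most $N-1$ times.
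\end{rem}

\subsection{Known results}

When $K$ is Lipschitz, Dobrushin's argument \cite{Do} gives
\begin{equation}\label{dob}
W_2(\mu_t,\rho_t)\leq Ce^{Ct}\,W_2(\mu_0,\rho_0)
\end{equation}
for any two solutions. For the Biot--Savart kernel, Loeper \cite{Lo} obtained a version of \eqref{dob} with a logarithmic loss, but \emph{both} solutions must have bounded densities, which excludes particles. The results on singular particle systems replace convergence in $W_2$ by stronger assumptions, of three kinds.

The first kind concerns the positions. Goodman, Hou and Lowengrub \cite{GHL} treat point vortices that start on a grid. Hauray \cite{Ha} and Carrillo, Choi and Hauray \cite{CCH} treat general kernels strictly less singular than the Coulomb force, under a condition on the minimal distance. For dislocations, Garroni, van Meurs, Peletier and Scardia \cite{GMPS} use a cut-off that is removed slowly as $N\to\infty$.

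The second kind concerns the energy. When $K=-\MM\nabla g$, Duerinckx \cite{Du} and Serfaty \cite{Se} introduced the modulated energy
\begin{equation}\label{defF}
F(\mu,\rho)=\iint_{x\neq y}g(x-y)\,d(\mu-\rho)(x)\,d(\mu-\rho)(y).
\end{equation}
For Coulomb and Riesz potentials they proved that the convergence $F\to0$ is propagated. This is more than convergence in $W_2$, as one sees by splitting each particle into a very tight pair. Rosenzweig \cite{Ro} reached bounded vorticities, and \cite{BJW,NRS,HRS} enlarged the class of potentials. The recent paper \cite{KL} asks which kernels admit the underlying commutator estimate, and hence a mean-field limit, and answers for K\"all\'en--Lehmann kernels. These works use the positivity of $\hat g$, in a quantitative form that fails for edge dislocations.

The third kind concerns all scales at once. Nguyen and Serfaty \cite{NS} propagate a multiscale metric built on heat kernels, for general kernels and smooth limit solutions. (We describe this preprint from memory of its abstract.) They obtain convergence on the whole lifespan of the smooth solution for sub-Coulomb singularities, and for Coulomb singularities if $d\leq2$. For Coulomb singularities and $d\geq3$ they obtain it for short times. We therefore claim no priority for the convergence of well-prepared planar particles to smooth solutions.

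To our knowledge, it was not known whether \eqref{dob} holds at the Coulomb singularity for an arbitrary measure $\mu_0$, even for point vortices of one sign. Nor was it known whether the positivity of $\hat g$ can be dropped for Coulomb-type potentials when $d\geq3$, beyond short times.

\subsection{Statement of the results}

We write $W(t)=W_2(\mu_t,\rho_t)$. Here is the main result.

\begin{thm}\label{th1}
Assume $(H_1)$ and $(H_2)$. Let $\rho\leq M$ be a bounded solution and $\mu$ a measure solution on $[0,T]$. There is a constant $C$, depending only on $d$ and $\Lambda$, such that the following holds for all $t\in[0,T]$.
\begin{enumerate}
\item If $\|\nabla u\|_{L^\infty}\leq L$ with $L\geq M$, then
$$W(t)\leq Ce^{CLt}\,W(0).$$
\item Without further assumption, with $\gamma=2^{-1-CMT}$ and $C'=C'(d,\Lambda,MT)$,
$$W(t)\leq C'\big(W(0)^\gamma+W(0)\big).$$
\end{enumerate}
\end{thm}

\begin{rem}
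The mean-field limit thus holds for \emph{every} sequence of initial configurations converging to $\rho_0$ in $W_2$, as long as $\rho$ stays bounded. For instance it holds almost surely for independent particles of law $\rho_0$. In the first case an initial error $O(N^{-1/d})$ is preserved. This order is optimal, because $W_2(\mu,\rho)\geq c(MN)^{-1/d}$ whenever $\mu$ has $N$ atoms.
\end{rem}

\begin{rem}
If $W(0)=0$ we get $\mu=\rho$. In particular, a Yudovich solution of the Euler equation whose vorticity is a probability density with finite second moment is unique among measure solutions. No energy condition is imposed on the competitor.
\end{rem}

When $d\geq3$ the Coulomb force does not satisfy $(H_2)$, and we use the energy to control close pairs. We only ask that the potential be repulsive in physical space.

\begin{thm}\label{th2}
Let $d\geq3$ and $K=-\MM\nabla g$, where $\MM$ is a matrix with $\MM\xi\cdot\xi\geq0$ for all $\xi$. Assume that $g$ is even and smooth away from $0$, that $\nabla g$ satisfies the bounds $(H_1)$ for every $k\geq0$ (with constants depending on $k$), and that
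$$
|x|\,|\nabla g(x)|\leq\Lambda\big(g(x)+\Lambda\big)\quad\mbox{for }0<|x|\leq1. \leqno{(H_3)}
$$
Let $\rho\leq M$ be a bounded solution with $\|\nabla u\|_{L^\infty}\leq L$ and $L\geq M$. Let $\mu$ be the empirical measure of a solution of $(P)$ without collision on $[0,T]$. Then $Y(t)=MW(t)^2+\max(F(\mu_t,\rho_t),0)$ satisfies
$$
Y(t)\leq Ce^{CLt}\,Y(0),\qquad C=C(d,g,\MM).
$$
\end{thm}

\begin{rem}
This covers $g=|x|^{-s}\Omega(x/|x|)$ for $0<s\leq d-2$ and any smooth, even, positive $\Omega$, for gradient as well as Hamiltonian dynamics. An example in $\R^3$ is $g=|x|^{-1}+\alpha x_1^2|x|^{-3}$ with $\alpha>1$. Its Fourier transform $4\pi((1+\alpha)|\xi|^2-2\alpha\xi_1^2)|\xi|^{-4}$ changes sign.
\end{rem}

Our last result allows weights of both signs. For non-negative measures of equal mass, let $\overline W$ be the quadratic Wasserstein distance built on the bounded metric $\min(|x-y|,1)$.

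\begin{thm}\label{th3}
Let $d=2$ and $K=x^\perp/(2\pi|x|^2)$. Let $\rho_0^\pm$ be non-zero bounded non-negative functions with disjoint compact supports. Let $\omega_t=\rho_t^+-\rho_t^-$ be the Yudovich solution with datum $\rho_0^+-\rho_0^-$, both parts being transported by its flow. Consider a solution of $(P)$ with real weights, such that
$$
\mu^+=\sum_{a_i>0}a_i\delta_{x_i}\quad\mbox{and}\quad\mu^-=\sum_{a_i<0}|a_i|\delta_{x_i}
$$
have the same masses as $\rho_0^+$ and $\rho_0^-$. Set $D(t)^2=\sum_\pm\overline W(\mu_t^\pm,\rho_t^\pm)^2$. For every $T$ there are $C,\gamma>0$, depending only on $T$ and $\rho_0^\pm$, such that $D(t)\leq CD(0)^\gamma$ for all $t\leq T$ before the first collision.
\end{thm}

Our truncation of the velocity is in the spirit of the work of Charve and Haspot \cite{CH} on non-local capillary fluids, which follows Hmidi \cite{Hm} and Danchin \cite{Da}. In \cite{CH}, convection is removed by following each dyadic block along the flow of the velocity truncated at the frequency of that block. The non-local term is estimated separately on each side of a threshold, and a symmetrization of its kernel provides the missing order of cancellation. This is done on short time intervals and then iterated. Our proof has analogous steps, but the truncation scale is the size of the gradient of a test function, and the threshold depends on the point.

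Some other ingredients also have precedents. Antisymmetry combined with a second moment is the basis of the localization theorem of Marchioro and Pulvirenti \cite{MP}. Smearing particles with individual radii is used in \cite{Se}, with nearest-neighbour distances as radii. Lemma \ref{midpoint} is a form of the comparison between $W_2^2$ and the second order Zolotarev distance, due to Rio on the line and to Bo{\l}botowski and Bouchitt\'e \cite{BB} in general.

Section 2 contains the estimates on the non-local term, at a fixed time. In Section 3 we perform the Lagrangian change of coordinates and prove the three theorems. The classical results that we use are stated in the appendix.

\section{Estimates on the non-local term}

In this section $\mu$ is a probability measure and $\rho\leq M$ a probability density, both with finite second moment, and $M\geq1$. We set $W=W_2(\mu,\rho)$ and assume $W>0$, since otherwise there is nothing to prove. We fix an optimal plan $\pi$, with first marginal $\mu$. For a Lipschitz vector field $v$ we put
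$$
\cR(v)=\frac12\iint_{x\neq y}\big(v(x)-v(y)\big)\cdot K(x-y)\,d\mu d\mu-\int v\cdot(K*\rho)\,d\mu .
$$
Formally this is $\int v\cdot K*(\mu-\rho)\,d\mu$. We shall prove the next two results.

\begin{prop}\label{force}
Under $(H_1)$ and $(H_2)$ we have $(\mu\otimes\mu)(\{x=y\})\leq CMW^2$ and
\begin{equation}\label{estR}
|\cR(v)|\leq CMW\|v\|_{L^2(\mu)}+C\|\nabla v\|_{L^\infty}\,Y,
\end{equation}
with $Y=MW^2$.
\end{prop}

\begin{prop}\label{energy}
Let $g$ and $K$ be as in Theorem \ref{th2}, and let $\mu$ have finitely many atoms and no diffuse part. Then \eqref{estR} holds with $Y=MW^2+\max(F(\mu,\rho),0)$. Moreover, for every bounded Lipschitz field $v$, the commutator
$$
I(v)=\iint_{x\neq y}\big(v(x)-v(y)\big)\cdot\nabla g(x-y)\,d(\mu-\rho)d(\mu-\rho)
$$
satisfies $|I(v)|\leq C\|\nabla v\|_{L^\infty}Y$.
\end{prop}

\subsection{Thresholds}

The threshold at a point is the scale above which $\mu$ looks like a bounded density. The important fact is that its mean square is controlled by $W^2$.

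\begin{lem}\label{threshold}
There is a $\frac14$-Lipschitz function $R$ on $\R^d$, with $\min(W,1)\leq R\leq C$, such that
\begin{equation}\label{growth}
\mu(B(x,r))\leq CMr^d\quad\mbox{for all }x\in\R^d\mbox{ and }r\geq R(x),
\end{equation}
\begin{equation}\label{R2}
\int R^2\,d\mu\leq CW^2 .
\end{equation}
\end{lem}

\textbf{Proof:} We call an open ball $B$ \emph{heavy} if $\mu(B)\geq2M|2B|$. Heavy balls have radius at most $C$. If $B=B(z,r)$ is heavy, then $\pi(B\times(2B)^c)\geq\mu(B)-M|2B|\geq\mu(B)/2$, so that
\begin{equation}\label{heavy}
r^2\mu(B)\leq2\int_{B\times\R^d}|x-y|^2\,d\pi .
\end{equation}
Let $R_0(x)$ be the supremum of $0$ and of the numbers $r-|x-z|/4$, where $B(z,r)$ is heavy. We set $R=\max(R_0,\min(W,1))$. This function is $\frac14$-Lipschitz. If $r>R(x)$ then $B(x,r)$ is not heavy, which gives \eqref{growth}.

We say that a heavy ball $B$ is \emph{maximal} if $11B$ is not heavy; in that case $\mu(11B)\leq11^d\mu(B)$. Every heavy ball lies in a concentric maximal one, so $R_0$ is unchanged if only maximal balls are used. By Vitali's lemma there are disjoint maximal balls $B_k$, of radii $r_k$, such that every maximal ball of radius $r$ meets some $B_k$ with $r\leq2r_k$.

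If $R_0(x)>0$, choose a maximal ball $B(z,r)$ with $r-|x-z|/4\geq R_0(x)/2$. Then $|x-z|<4r$ and $R_0(x)\leq2r$. For the corresponding $k$ we get $x\in11B_k$ and $R_0(x)\leq4r_k$. Using \eqref{heavy},
$$
\int R_0^2\,d\mu\leq16\sum_kr_k^2\,\mu(11B_k)\leq16\cdot11^d\sum_kr_k^2\,\mu(B_k)\leq CW^2.\quad\blacksquare
$$

The set of close pairs is
$$
\cP=\big\{(x,y):\ |x-y|<4\max(R(x),R(y))\big\}.
$$
It contains the diagonal. Since $d\geq2$ and $R\leq C$, Lemma \ref{threshold} gives
\begin{equation}\label{pairs}
(\mu\otimes\mu)(\cP)\leq2\int\mu\big(B(x,4R(x))\big)\,d\mu\leq CM\int R^d\,d\mu\leq CMW^2 .
\end{equation}

\subsection{Estimates above the threshold}

Fix a smooth radial probability density $\phi$ supported in the open unit ball, and write $\phi_r=r^{-d}\phi(\cdot/r)$. The radial function
$$
\chi=\tfrac43\phi_{1/2}-\tfrac13\phi
$$
has integral $1$, and its moments of order $1$ and $2$ vanish. We smear $\mu$ at the scale $R$ by setting
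$$
S\varphi(z)=\int\varphi(x)\,\chi_{R(x)}(z-x)\,d\mu(x),\qquad f=S1-\rho .
$$

\begin{lem}\label{smear}
We have $\|S\varphi\|_{L^2}\leq C\sqrt M\|\varphi\|_{L^2(\mu)}$, and the same bound holds with $|\chi|$ in place of $\chi$. Moreover $f\in L^1\cap L^\infty$ and $\|f\|_{\dot H^{-1}}\leq C\sqrt M\,W$.
\end{lem}

\textbf{Proof:} If $|z-x|<R(x)$ then $\frac45R(z)\leq R(x)\leq\frac43R(z)$. So \eqref{growth} gives
\begin{equation}\label{dens}
\sup_z\int R(x)^{-d}\,{\bf 1}_{\{|z-x|<R(x)\}}\,d\mu(x)\leq CM .
\end{equation}
The first assertion follows from the Cauchy--Schwarz inequality and Fubini's theorem. Next, $f=\frac43(\mu^1-\rho)-\frac13(\mu^2-\rho)$, where $\mu^1$ and $\mu^2$ are defined like $S1$ with $\phi_{1/2}$ and $\phi$ in place of $\chi$. These are probability densities, bounded by $CM$ thanks to \eqref{dens}. They satisfy $W_2(\mu^i,\mu)\leq\|R\|_{L^2(\mu)}\leq CW$. We conclude with Loeper's inequality \eqref{loeper}. $\blacksquare$

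\medskip
For a kernel $k$ we write $k^{x,y}=k*\chi_{R(x)}*\chi_{R(y)}$. This function has the parity of $k$, and $k^{x,y}=k^{y,x}$.

\begin{lem}\label{kernel}
Let $j\in\{0,1\}$ and $\alpha=d-2+j>0$. Let $k$ be compactly supported, with $|\nabla^nk(z)|\leq C|z|^{-\alpha-n}$ for $n\leq3$. Then
\begin{equation}\label{k1}
\int|z|^i\,|k-k*\chi_r|\,dz\leq Cr^{2-j+i}\quad(0\leq i\leq j,\ r>0),\qquad|\hat k(\xi)|\leq C|\xi|^{j-2},
\end{equation}
and
\begin{equation}\label{k2}
\iint_{\cP}|x-y|^j\,|k^{x,y}(x-y)|\,d\mu d\mu+\iint_{\cP^c}|x-y|^j\,|(k-k^{x,y})(x-y)|\,d\mu d\mu\leq CMW^2 .
\end{equation}
\end{lem}

\textbf{Proof:} Let $\sigma$ be $\chi_r$, or $\chi_r*\chi_{r'}$ with $r'\leq r$. It is supported in $B(0,2r)$, is bounded by $Cr^{-d}$, has integral $1$, and its moments of order $1$ and $2$ vanish. Hence, using Taylor's formula for the second bound,
$$
|k*\sigma(z)|\leq Cr^{-\alpha}\ \mbox{ for all }z,\qquad|(k-k*\sigma)(z)|\leq Cr^3|z|^{-\alpha-3}\ \mbox{ for }|z|\geq4r .
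$$
Integration gives the first part of \eqref{k1}. With $i=0$ it implies $|\hat k(\xi)|\,|1-\hat\chi(r\xi)|\leq Cr^{2-j}$, and we choose $r=A/|\xi|$ with $A$ so large that $|\hat\chi|\leq\frac12$ on the sphere of radius $A$.

In \eqref{k2} we may restrict, by symmetry, to the pairs with $R(y)\leq R(x)=r$. For fixed $x$ the integral in $y$ is at most
$$
Cr^{2-d}\mu(B(x,4r))+C\int_{|x-y|\geq4r}\frac{r^3}{|x-y|^{d+1}}\,d\mu(y).
$$
By \eqref{growth}, applied on dyadic annuli, this is at most $CMr^2$. It remains to use \eqref{R2}. $\blacksquare$

\subsection{End of the proof of Proposition \ref{force}}

Let $\zeta$ be a smooth radial function supported in $B(0,1)$ and equal to $1$ on $B(0,\frac12)$. We write $K=K_1+K_2$ with $K_1=\zeta K$. The kernel $K_2$ is odd, bounded and Lipschitz. Its contribution to $\cR(v)$ is $\int v\cdot K_2*(\mu-\rho)\,d\mu$, which is bounded by $CW\|v\|_{L^2(\mu)}$.

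The kernel $K_1$ satisfies the assumptions of Lemma \ref{kernel} with $j=1$. As $K_1^{x,y}$ is odd and symmetric in $(x,y)$,
\begin{equation}\label{symm}
\int Sv\cdot(K_1*S1)\,dz=\frac12\iint\big(v(x)-v(y)\big)\cdot K_1^{x,y}(x-y)\,d\mu d\mu .
\end{equation}
The contribution of $K_1$ to $\cR(v)$ is therefore $\cR_1+\cR_2+\cR_3$, where
$$
\begin{cases}
\cR_1=\displaystyle\int Sv\cdot(K_1*f)\,dz,\\[2mm]
\cR_2=\displaystyle-\int v(x)\cdot\big((K_1-K_1*\chi_{R(x)})*\rho\big)(x)\,d\mu(x),\\[2mm]
\cR_3=\displaystyle\frac12\iint_{x\neq y}\big(v(x)-v(y)\big)\cdot(K_1-K_1^{x,y})(x-y)\,d\mu d\mu .
\end{cases}
$$
By \eqref{k1}, $\|K_1*f\|_{L^2}\leq C\|f\|_{\dot H^{-1}}$, so Lemma \ref{smear} gives $|\cR_1|\leq CMW\|v\|_{L^2(\mu)}$. By \eqref{k1} again, $|\cR_2|\leq CM\int|v|R\,d\mu$, which has the same bound. We estimate $\cR_3$ with \eqref{k2}. Altogether,
\begin{equation}\label{general}
|\cR(v)|\leq CMW\|v\|_{L^2(\mu)}+C\|\nabla v\|_{L^\infty}\big(MW^2+\cN(K_1)\big),
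\end{equation}
where
$$
\cN(k)=\iint_{\cP\cap\{x\neq y\}}|x-y|\,|k(x-y)|\,d\mu d\mu .
$$
So far $(H_2)$ has not been used. Under $(H_2)$ the integrand of $\cN(K_1)$ is bounded, and \eqref{pairs} ends the proof. $\blacksquare$

\subsection{Proof of Proposition \ref{energy}}

We write $g=g_1+g_2$ with $g_1=\zeta g$. Lemma \ref{kernel} applies to $g_1$ with $j=0$ and to $\nabla g_1$ with $j=1$. The function $g_2$ vanishes near $0$, and $\nabla g_2$, $\nabla^2g_2$, $|z|\nabla^3g_2$ are bounded.

\textbf{The regular part.} For a kernel $A(x,x')$, the integral $\iint A\,d(\mu-\rho)d(\mu-\rho)$ is the second order difference
$$
\iint\big(A(x,x')-A(x,y')-A(y,x')+A(y,y')\big)\,d\pi(x,y)\,d\pi(x',y').
$$
It is thus bounded by $\|\nabla_x\nabla_{x'}A\|_{L^\infty}W^2$. Consequently $g_2$ contributes at most $CW^2$ to $|F|$, and at most $C\|\nabla v\|_{L^\infty}W^2$ to $|I(v)|$.

\textbf{The close pairs.} The contribution of $g_1$ to $F$ is equal to
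\begin{multline*}
\iint_{\cP\cap\{x\neq y\}}g_1\,d\mu d\mu+\int f\,(g_1*f)\,dz-\iint_\cP g_1^{x,y}\,d\mu d\mu\\
+\iint_{\cP^c}(g_1-g_1^{x,y})\,d\mu d\mu-2\int\big((g_1-g_1*\chi_{R(x)})*\rho\big)(x)\,d\mu(x),
\end{multline*}
the kernels in the double integrals being evaluated at $x-y$. By Lemmas \ref{threshold}, \ref{smear} and \ref{kernel}, all the terms but the first are bounded in absolute value by $CMW^2$. No sign of $\hat g_1$ is needed here. Condition $(H_3)$ gives $|z||\nabla g_1|\leq\Lambda g_1+C$ on $\R^d\setminus\{0\}$. With \eqref{pairs} we deduce
\begin{equation}\label{near}
\cN(\nabla g_1)\leq\Lambda F+CMW^2\leq CY .
\end{equation}
The proof of \eqref{general} applies to the splitting $K=-\MM\nabla g_1-\MM\nabla g_2$, and \eqref{estR} follows.

\textbf{The commutator.} Let $I_1$ be the contribution of $g_1$ to $I(v)$, and set
$$
\tilde I=2\int(Sv-v\rho)\cdot(\nabla g_1*f)\,dz .
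$$
Expanding, and symmetrizing as in \eqref{symm}, we find
\begin{multline*}
I_1-\tilde I=\iint_{x\neq y}\big(v(x)-v(y)\big)\cdot\big(\nabla g_1-(\nabla g_1)^{x,y}\big)(x-y)\,d\mu d\mu\\
-2\iint\big(v(x)-v(y)\big)\cdot\big(\nabla g_1-\nabla g_1*\chi_{R(x)}\big)(x-y)\,\rho(y)\,dy\,d\mu(x).
\end{multline*}
By \eqref{k2}, \eqref{near} and \eqref{k1} with $i=1$, this is at most $C\|\nabla v\|_{L^\infty}Y$ in absolute value.

Next, $Sv-v\rho=vf+e$, where
$$
|e(z)|=|Sv(z)-v(z)S1(z)|\leq\|\nabla v\|_{L^\infty}\int R(x)\,|\chi_{R(x)}(z-x)|\,d\mu(x).
$$
Lemma \ref{smear} gives $\|e\|_{L^2}\leq C\|\nabla v\|_{L^\infty}\sqrt MW$. So $e$ contributes at most $C\|\nabla v\|_{L^\infty}MW^2$ to $|\tilde I|$. What remains is
$$
2\int f\,v\cdot(\nabla g_1*f)\,dz=\sum_k\big\langle[v_k,T_k]f,f\big\rangle,\qquad T_k=\partial_kg_1*\cdot\ .
$$
We have $f=\div E$ with $E=\nabla\Delta^{-1}f\in H^1$, and $\|E\|_{L^2}=\|f\|_{\dot H^{-1}}$. For all indices $a,b$,
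$$
\partial_a[v_k,T_k]\partial_b=[v_k,\partial_aT_k\partial_b]+(\partial_av_k)\,T_k\partial_b+\partial_aT_k\,(\partial_bv_k).
$$
The operator $T_k$ has a symbol of order $-1$, by \eqref{symbol}. Thanks to the Coifman--Meyer theorem, each of the three operators on the right is bounded on $L^2$ with norm at most $C\|\nabla v\|_{L^\infty}$. The remaining term is therefore bounded by $C\|\nabla v\|_{L^\infty}\|f\|_{\dot H^{-1}}^2$, and Lemma \ref{smear} concludes. $\blacksquare$

\section{Proof of the stability estimates}

\subsection{Presentation of the difficulties}

The usual proof of \eqref{dob} differentiates $W^2$. This leads to $\cR(v)$ with $v$ the optimal displacement field, which is not Lipschitz, so \eqref{estR} cannot be used. We shall instead bound $W^2$ from above by means of a test function with bounded Hessian, and carry this function backward in time.

Here convection is an obstacle. If we transport the test function by the flow of $u$, its Hessian involves $\nabla^2u$, which we do not control. If we use the flow of $\phi_\eta*u$ instead, we create an error of size $\eta|\nabla\psi|$ in the equation and a term of size $|\nabla\psi|/\eta$ in the equation for the Hessian. The first should be $O(|\nabla\psi|^2)$ and the second $O(1)$. This forces the choice $\eta\simeq|\nabla\psi|$, which varies from point to point.

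We treat Lipschitz and log-Lipschitz velocities together, by assuming that for some $\ee>0$ and $L\geq M$,
\begin{equation}\label{U}
|u(t,x)-u(t,y)|\leq L\big(|x-y|+\ee\big).
\end{equation}
If $u$ is $L$-Lipschitz, this holds for all $\ee>0$. For any bounded solution, \eqref{loglip} shows that it holds for $0<\ee\leq1$ with
\begin{equation}\label{Leps}
L=C_1M\log(e/\ee).
\end{equation}

\subsection{Lagrangian change of coordinates}

\begin{prop}\label{lagr}
There are $c_0,C>0$, depending only on $d$, with the following property. Let $u$ be bounded and continuous on $[t_0,t]\times\R^d$ and satisfy \eqref{U}, with $L(t-t_0)\leq c_0$. Let $\theta$ be smooth with $|\nabla^2\theta|\leq2$. Then there is a test function $\psi$ on $[t_0,t]\times\R^d$ such that $\psi(t)=\theta$, $|\nabla^2\psi|\leq5$, the function $\beta=\ee^2+|\nabla\psi|^2$ is $C^1$, and
\begin{equation}\label{transp}
|(\partial_s+u\cdot\nabla)\psi|+|(\partial_s+u\cdot\nabla)\beta|\leq CL\beta .
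\end{equation}
Moreover $\|\nabla\psi\|_{L^\infty}\leq C\|\nabla\theta\|_{L^\infty}$ and $|\partial_s\psi|\leq\|u\|_{L^\infty}|\nabla\psi|$.
\end{prop}

\textbf{Proof:} Let $u_\eta=\phi_\eta*u$ with $\eta\geq\ee$. On $B(x,\eta)$ we have $|u-u(x)|\leq2L\eta$. A derivative of order $n\geq1$ of $\phi_\eta(x-\cdot)$ with respect to $(x,\eta)$ has mean zero and $L^1$ norm $C\eta^{-n}$. Therefore
$$
|u_\eta-u|\leq2L\eta,\qquad|\nabla_{x,\eta}^nu_\eta|\leq CL\eta^{1-n}\quad(n=1,2).
$$
We introduce the Hamiltonian
$$
H(s,x,p)=p\cdot u_{\eta(p)}(s,x),\qquad\eta(p)=\sqrt{\ee^2+|p|^2}.
$$
Since $|p|\leq\eta$, $|\nabla\eta|\leq1$ and $|\nabla^2\eta|\leq C/\eta$, we obtain
\begin{equation}\label{estH}
|H-p\cdot u|\leq CL\eta^2,\quad|\nabla_pH-u|\leq CL\eta,\quad|\nabla_xH|\leq CL|p|,\quad|\nabla^2_{x,p}H|\leq CL .
\end{equation}
The Lagrangian coordinates are given by the flow
$$
\begin{cases}
\partial_sX=\nabla_pH(s,X,P),&X(t,z)=z,\\
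\partial_sP=-\nabla_xH(s,X,P),&P(t,z)=\nabla\theta(z).
\end{cases}
$$
This vector field is continuous in time, smooth in $(x,p)$ and $CL$-Lipschitz. By Gronwall's lemma, if $c_0$ is small then $|D_zX-I_d|\leq\frac12$ and $|D_zP|\leq\frac52$ on $[t_0,t]$. In particular $X(s,\cdot)$ is a diffeomorphism of $\R^d$. Define $\psi$ by
$$
\psi(s,X(s,z))=\theta(z)-\int_s^t(P\cdot\nabla_pH-H)(\tau,X,P)\,d\tau .
$$
The classical computation of the method of characteristics gives $\nabla\psi(s,X)=P$ and $\partial_s\psi+H(s,x,\nabla\psi)=0$. Hence $q=\nabla\psi$ is $C^1$, $|\nabla q|\leq5$, and the first half of \eqref{transp} follows from \eqref{estH}.

Along the flow we have $\partial_sq+\nabla_pH\cdot\nabla q=-\nabla_xH$. So
$$
|(\partial_s+u\cdot\nabla)q|\leq5|u-\nabla_pH|+|\nabla_xH|\leq CL\,\eta(q),
$$
which gives the second half. The last assertions come from $|\partial_sP|\leq CL|P|$ and $|H|\leq\|u\|_{L^\infty}|p|$. $\blacksquare$

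\subsection{Precisions on the Wasserstein distance}

The Kantorovich potentials are only semi-concave or semi-convex. The potential at the midpoint of the geodesic has a bounded Hessian, and it still detects a fixed fraction of the distance.

\begin{lem}\label{midpoint}
Let $\mu,\rho$ be probability measures with finite second moments, and $W=W_2(\mu,\rho)$. There is a smooth function $\theta$ such that
$$
|\nabla^2\theta|\leq2,\qquad\|\nabla\theta\|_{L^2(\rho)}\leq3W,\qquad\int\theta\,d(\mu-\rho)\geq\tfrac14W^2 .
$$
\end{lem}

\textbf{Proof:} We may assume $W>0$. Let $\pi$ be an optimal plan. There is a convex function $\varphi$ such that $x\in\partial\varphi(y)$ for $\pi$-almost every $(x,y)$. Let $h$ be its Moreau envelope (see the appendix) and set $\theta_0(z)=h(2z)-|z|^2$. As $0\leq\nabla^2h\leq I_d$, we have $|\nabla^2\theta_0|\leq2$. As $\nabla h(x+y)=x$,
$$
\nabla\theta_0\Big(\frac{x+y}2\Big)=x-y\qquad\pi\mbox{-almost everywhere}.
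$$
It follows that $|\nabla\theta_0(y)|\leq2|x-y|$. Taylor's formula at the midpoint gives
$$
\theta_0(x)-\theta_0(y)\geq|x-y|^2-2\Big|\frac{x-y}2\Big|^2=\frac12|x-y|^2 .
$$
We take $\theta=\phi_r*\theta_0$ with $r=W/4$. Since $|\theta-\theta_0|\leq r^2$ and $|\nabla\theta-\nabla\theta_0|\leq2r$, integration against $\pi$ gives the result. $\blacksquare$

\subsection{End of the proof}

We begin with an estimate common to Theorems \ref{th1} and \ref{th2}. We set $Y=MW^2$ in the first case, and keep the definition of Theorem \ref{th2} in the second. Assume \eqref{U}, and consider an interval $[t_0,t_0+\tau]\subset[0,T]$ with $L\tau\leq c_0$. We denote by $W_*$ and $Y_*$ the suprema of $W$ and $Y$ on this interval. They are finite.

Fix $t$ in the interval. Let $\theta$ be given by Lemma \ref{midpoint} for $(\mu_t,\rho_t)$, and let $\psi,\beta$ be given by Proposition \ref{lagr}. We test $(MF)$ with $\beta$. By \eqref{transp} and Gronwall's lemma, for $t_0\leq s\leq t$,
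$$
\int\beta\,d\rho_s\leq C\int\beta(t)\,d\rho_t\leq C(\ee^2+W_*^2).
$$
Since $\nabla\psi$ is $5$-Lipschitz, an optimal plan between $\mu_s$ and $\rho_s$ transfers this bound to $\mu_s$:
\begin{equation}\label{beta}
\int\beta\,d(\mu_s+\rho_s)\leq C(\ee^2+W_*^2).
\end{equation}
We now test both equations with $\psi$:
\begin{multline}\label{duality}
\int\theta\,d(\mu_t-\rho_t)=\int\psi(t_0)\,d(\mu_{t_0}-\rho_{t_0})\\
+\int_{t_0}^t\Big(\int(\partial_s+u\cdot\nabla)\psi\,d(\mu_s-\rho_s)+\cR(\nabla\psi)\Big)ds+\mathcal D .
\end{multline}
Here $\mathcal D$ is the defect allowed by \eqref{weak}. It is zero in Theorem \ref{th2}, and $|\mathcal D|\leq C\tau Y_*$ in Theorem \ref{th1}, by Proposition \ref{force}.

By Taylor's formula, the first term on the right is at most
$$
W(t_0)\|\nabla\psi(t_0)\|_{L^2(\rho_{t_0})}+\tfrac52W(t_0)^2\leq CW(t_0)(\ee+W_*).
$$
The time integral is estimated by \eqref{transp}, \eqref{beta} and \eqref{estR}. Recalling that $M\leq L$, we get
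$$
\tfrac14W(t)^2\leq CW(t_0)(\ee+W_*)+CL\tau(\ee^2+W_*^2)+C\tau Y_* .
$$
We take the supremum over $t$ and use Young's inequality. If $L\tau$ is smaller than a suitable constant, we obtain
\begin{equation}\label{local}
W_*^2\leq C\big(W(t_0)^2+\ee^2+\tau Y_*\big).
\end{equation}

\textbf{Proof of Theorem \ref{th1}:} Here $\tau Y_*\leq L\tau W_*^2$. So there is $c_1>0$ such that $W_*\leq C(W(t_0)+\ee)$ whenever $L\tau\leq c_1$. Cutting $[0,t]$ into at most $1+Lt/c_1$ such intervals, we find
\begin{equation}\label{global}
W(t)\leq Ce^{CLt}\big(W(0)+\ee\big).
\end{equation}
If $u$ is Lipschitz, we let $\ee\to0$ and get the first assertion.

In general we take $L$ from \eqref{Leps}. For $t\leq T_1=(2CC_1M)^{-1}$, estimate \eqref{global} becomes $W(t)\leq C\ee^{-1/2}(W(0)+\ee)$. We choose $\ee=\min(W(0),1)$, or let $\ee\to0$ if $W(0)=0$. This gives $W(t)\leq C(W(0)^{1/2}+W(0))$ on $[0,T_1]$. The second assertion follows after at most $1+T/T_1$ iterations. $\blacksquare$

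\medskip
\textbf{Proof of Theorem \ref{th2}:} We need the evolution of $F$, which is computed as in \cite{Se}. Let
$$
w=\nabla g*\rho,\qquad G_i=\sum_{j\neq i}a_j\nabla g(x_i-x_j)-w(x_i),
$$
so that $\dot x_i=u(x_i)-\MM G_i$. Equation $(MF)$ gives
$$
\partial_t(g*\rho)(x)=-\int\nabla g(x-y)\cdot u(y)\,d\rho(y),\qquad\frac d{dt}\iint g\,d\rho d\rho=2\int u\cdot w\,d\rho .
$$
These formulas are justified by mollifying $g$, because $\nabla g\in L^1+L^\infty$ and $\rho$, $u$ are bounded. Therefore
\begin{align*}
\frac{dF}{dt}&=2\sum_ia_i\,\dot x_i\cdot G_i+2\sum_ia_i\int\nabla g(x_i-y)\cdot u(y)\,d\rho(y)+2\int u\cdot w\,d\rho\\
&=I(u)-2\sum_ia_i\,\MM G_i\cdot G_i .
\end{align*}
By Proposition \ref{energy}, $dF/dt\leq CLY$. We add this to \eqref{local} multiplied by $M$, in which we let $\ee\to0$. The result is
$$
Y_*\leq CY(t_0)+CL\tau Y_* .
$$
The last term is absorbed when $L\tau$ is small, and we iterate as before. $\blacksquare$

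\subsection{Extension of the results}

\begin{rem}
Estimate \eqref{global} still holds if $\mu$ is a measure solution for another odd kernel $K'$, which satisfies $(H_1)$, $(H_2)$ and $\|K-K'\|_{L^1}\leq\ee$. Indeed, Proposition \ref{force} applies to $K'$, and the only new term in \eqref{duality} is $\int\nabla\psi\cdot(K'-K)*\rho\,d\mu_s$, which is at most $M\ee\|\nabla\psi\|_{L^2(\mu_s)}$. Blob methods and cut-off models thus converge with no relation between the cut-off and $N$.
\end{rem}

We finally turn to vortices of both signs. Since tight dipoles may travel very fast, we cannot follow $\mu^+$ and $\mu^-$ separately, and we only test $\mu=\mu^+-\mu^-$. The separation of the supports allows a single test function to detect both parts.

\medskip
\textbf{Proof of Theorem \ref{th3}:} Constants may now depend on $T$ and $\rho_0^\pm$, which also takes care of the normalization of the masses. The velocity $u=K*\omega$ is bounded and satisfies \eqref{U} with $L=C\log(e/\ee)$. Its flow is a continuous family of homeomorphisms. So for $t\leq T$ the supports $A^\pm$ of $\rho_t^\pm$ stay in a fixed ball, at distance at least $8\delta>0$ from each other.

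\textbf{Removal of the stray vortices.} At a given time, let $U^\pm$ be the closed $2\delta$-neighbourhood of $A^\pm$, and let
$$
m=\mu^+(\R^2\setminus U^+)+\mu^-(\R^2\setminus U^-).
$$
We define $\bar\mu^\pm$ by moving the part of $\mu^\pm$ outside $U^\pm$ to a point of $A^\pm$. Any plan moves that part by at least $2\delta$, and $U^\pm$ is bounded. Together with the triangle inequality for $\overline W$, this gives
\begin{equation}\label{equiv}
C^{-1}D^2\leq m+\sum_\pm W_2(\bar\mu^\pm,\rho^\pm)^2\leq CD^2 .
\end{equation}

\textbf{The final test function.} Let $\theta^\pm$ be given by Lemma \ref{midpoint} for $(\bar\mu^\pm,\rho^\pm)$, with $\theta^\pm(0)=0$. Their $C^2$ norms are bounded on a fixed large ball. We take cut-offs $\zeta^\pm,\sigma^\pm$, with values in $[0,1]$ and bounded in $C^2$, such that:
\begin{itemize}
\item $\zeta^\pm=1$ on $U^\pm$, and $\zeta^\pm$ is supported in the $3\delta$-neighbourhood of $A^\pm$;
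\item $\sigma^\pm=1$ near $A^\pm$, and $\sigma^\pm$ is supported in $U^\pm$.
\end{itemize}
With $\sigma=\sigma^+-\sigma^-$, the equality of the masses gives
$$
-\int\sigma\,d(\mu-\omega)=\int(1-\sigma)\,d\mu^++\int(1+\sigma)\,d\mu^-\geq m .
$$
On the other hand,
$$
\int(\zeta^+\theta^+-\zeta^-\theta^-)\,d(\mu-\omega)\geq\frac14\sum_\pm W_2(\bar\mu^\pm,\rho^\pm)^2-Cm .
$$
Let $\theta=c(\zeta^+\theta^+-\zeta^-\theta^--B\sigma)$, with $B$ large and then $c$ small. This function is bounded in $C^1$ and $|\nabla^2\theta|\leq2$. By \eqref{equiv},
$$
\int\theta\,d(\mu-\omega)\geq C^{-1}D^2,\qquad\int|\nabla\theta|^2\,d(\rho^++\rho^-)\leq CD^2 .
$$

\textbf{The non-local term.} Let $v$ be a field with $\|v\|_{L^\infty}+\|\nabla v\|_{L^\infty}\leq C$, and define $\cR(v)$ with $(\mu,\omega)$ in place of $(\mu,\rho)$. The integrands are bounded, so replacing $\mu$ by $\bar\mu^+-\bar\mu^-$ changes $\cR(v)$ by at most $Cm$. After this change, $\cR(v)$ is the sum of the quantities $\cR(v)$ of the two pairs $(\bar\mu^\pm,\rho^\pm)$ and of
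$$
-\int v\cdot K*(\bar\mu^--\rho^-)\,d\bar\mu^+-\int v\cdot K*(\bar\mu^+-\rho^+)\,d\bar\mu^- .
$$
Proposition \ref{force} applies to the first two. In the cross terms, $K$ is only evaluated on $\{|z|\geq4\delta\}$, where it is Lipschitz. Using \eqref{equiv} we get
\begin{equation}\label{signed}
|\cR(v)|\leq CD\,\|v\|_{L^2(\rho^++\rho^-)}+CD^2 .
\end{equation}

\textbf{Conclusion.} On an interval $[t_0,t_0+\tau]$ with $L\tau$ small, we apply Proposition \ref{lagr} to the function $\theta$ built at time $t$. Then $\psi$, $\nabla\psi$ and $\nabla^2\psi$ are bounded. With $\ell=\min(|x-y|,1)$, it follows that
$$
|\nabla\psi(x)-\nabla\psi(y)|\leq C\ell,\qquad|\psi(x)-\psi(y)|\leq C\ell\big(|\nabla\psi(y)|+\ell\big).
$$
Both $\rho^\pm$ are transported by $u$. Writing $D_*$ for the supremum of $D$ on the interval, we obtain as in \eqref{beta} that $\int\beta\,d(\mu_s^\pm+\rho_s^\pm)\leq C(\ee^2+D_*^2)$. Identity \eqref{duality} holds for $\mu-\omega$, without defect. With \eqref{transp} and \eqref{signed} it yields
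$$
D(t)^2\leq CD(t_0)(\ee+D_*)+CL\tau(\ee^2+D_*^2).
$$
Hence \eqref{global} holds for $D$. We finish as for the second assertion of Theorem \ref{th1}, noting that $D$ is bounded. $\blacksquare$

\section{Appendix}

\subsection{Optimal transport}

We use two facts about probability measures with finite second moments.

First, an optimal plan for $W_2$ is concentrated on the subdifferential of a proper, lower semi-continuous, convex function $\varphi$ (see \cite{Vi}, Chapter 2). The Moreau envelope $h(w)=\inf_y(\varphi(y)+\frac12|w-y|^2)$ is convex and differentiable. Its gradient is $1$-Lipschitz, and $\nabla h(y+x)=x$ whenever $x\in\partial\varphi(y)$.

Second, Loeper \cite{Lo} proved that two bounded densities satisfy
\begin{equation}\label{loeper}
\|\rho_1-\rho_2\|_{\dot H^{-1}}\leq\max\big(\|\rho_1\|_{L^\infty},\|\rho_2\|_{L^\infty}\big)^{1/2}\,W_2(\rho_1,\rho_2).
\end{equation}

\subsection{Singular integrals}

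Under $(H_1)$, the velocity of a bounded solution is continuous in $(t,x)$ and bounded by $CM$. Splitting the convolution at the distance $2|x-y|$ gives the usual estimate
\begin{equation}\label{loglip}
|u(t,x)-u(t,y)|\leq CM|x-y|\Big(1+\log_+\frac1{|x-y|}\Big).
\end{equation}
As $u$ is bounded and the second moments are finite, $(MF)$ may be tested, after a cut-off, with any $C^1$ function that grows at most quadratically together with its first derivatives.

The potential $g_1$ of Section 2.4 can be written $\sum_{n\geq0}2^{n(d-2)}\gamma_n(2^nx)$, where the $\gamma_n$ form a bounded family in $C_c^\infty$. Hence $\hat g_1(\xi)=\sum_n2^{-2n}\hat\gamma_n(2^{-n}\xi)$, and for every multi-index $\alpha$,
\begin{equation}\label{symbol}
|\partial^\alpha\hat g_1(\xi)|\leq C_\alpha(1+|\xi|)^{-2-|\alpha|}.
\end{equation}
Finally, the theorem of Coifman and Meyer \cite{CM} reads as follows. If $|\partial^\alpha a(\xi)|\leq C_\alpha(1+|\xi|)^{1-|\alpha|}$ for all $\alpha$, then for every Lipschitz function $b$,
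$$
\|[b,a(D)]\|_{L^2\to L^2}\leq C\|\nabla b\|_{L^\infty}.
$$

\begin{thebibliography}{99}
\bibitem{BB} K. Bo{\l}botowski, G. Bouchitt\'e, Sharp inequalities between Zolotarev and Wasserstein distances in $\mathcal P_2(\R^d)$, preprint (2025).
\bibitem{BJW} D. Bresch, P.-E. Jabin, Z. Wang, Modulated free energy and mean field limit, S\'eminaire Laurent Schwartz (2019--2020).
\bibitem{CCH} J. A. Carrillo, Y.-P. Choi, M. Hauray, The derivation of swarming models: mean-field limit and Wasserstein distances, in \emph{Collective dynamics from bacteria to crowds}, Springer (2014).
\bibitem{CH} F. Charve, B. Haspot, On a Lagrangian method for the convergence from a non-local to a local Korteweg capillary fluid model, J. Funct. Anal. 265 (2013).
\bibitem{CM} R. Coifman, Y. Meyer, Commutateurs d'int\'egrales singuli\`eres et op\'erateurs multilin\'eaires, Ann. Inst. Fourier 28 (1978).
\bibitem{Da} R. Danchin, Uniform estimates for transport-diffusion equations, J. Hyperbolic Differ. Equ. 4 (2007).
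\bibitem{De} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, J. Amer. Math. Soc. 4 (1991).
\bibitem{Do} R. L. Dobrushin, Vlasov equations, Funct. Anal. Appl. 13 (1979).
\bibitem{Du} M. Duerinckx, Mean-field limits for some Riesz interaction gradient flows, SIAM J. Math. Anal. 48 (2016).
\bibitem{GMPS} A. Garroni, P. van Meurs, M. Peletier, L. Scardia, Convergence and non-convergence of many-particle evolutions with multiple signs, Arch. Ration. Mech. Anal. 235 (2020).
\bibitem{GHL} J. Goodman, T. Hou, J. Lowengrub, Convergence of the point vortex method for the 2-D Euler equations, Comm. Pure Appl. Math. 43 (1990).
\bibitem{Ha} M. Hauray, Wasserstein distances for vortices approximation of Euler-type equations, Math. Models Methods Appl. Sci. 19 (2009).
\bibitem{HRS} E. Hess-Childs, M. Rosenzweig, S. Serfaty, A sharp commutator estimate for all Riesz modulated energies, preprint (2025).
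\bibitem{Hm} T. Hmidi, R\'egularit\'e h\"old\'erienne des poches de tourbillon visqueuses, J. Math. Pures Appl. 84 (2005).
\bibitem{Lo} G. Loeper, Uniqueness of the solution to the Vlasov--Poisson system with bounded density, J. Math. Pures Appl. 86 (2006).
\bibitem{MP} C. Marchioro, M. Pulvirenti, Vortices and localization in Euler flows, Comm. Math. Phys. 154 (1993).
\bibitem{NRS} Q.-H. Nguyen, M. Rosenzweig, S. Serfaty, Mean-field limits of Riesz-type singular flows, Ars Inven. Anal. (2022).
\bibitem{NS} Q.-H. Nguyen, S. Serfaty, Singular mean-field limits via a multiscale mollification metric, preprint (2026).
\bibitem{Po} F. Poupaud, Diagonal defect measures, adhesion dynamics and Euler equation, Methods Appl. Anal. 9 (2002).
\bibitem{Ro} M. Rosenzweig, Mean-field convergence of point vortices to the incompressible Euler equation with vorticity in $L^\infty$, Arch. Ration. Mech. Anal. 243 (2022).
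\bibitem{Sc} S. Schochet, The point-vortex method for periodic weak solutions of the 2-D Euler equations, Comm. Pure Appl. Math. 49 (1996).
\bibitem{Se} S. Serfaty, Mean field limit for Coulomb-type flows (with an appendix joint with M. Duerinckx), Duke Math. J. 169 (2020).
\bibitem{Vi} C. Villani, \emph{Topics in optimal transportation}, American Mathematical Society (2003).
\bibitem{KL} First-order commutator estimates for K\"all\'en--Lehmann type kernels, arXiv:2612.16556 (2026).
\end{thebibliography}

\end{document}
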